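\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\nm}[1]{\left\Vert#1\right\Vert}
\newcommand{\br}[1]{\langle#1\rangle}
\newcommand{\step}[1]{\medskip\noindent Step #1\\}
\def\e{\epsilon}
\def\p{\partial}
\def\ls{\lesssim}
\def\ud{\,\mathrm{d}}
\def\R{\mathbb{R}}
\def\LL{\mathcal{L}}
\def\pk{\mathbb{P}}
\def\pp{\mathcal{P}}
\def\ee{\mathfrak{e}}
\def\hh{\mathfrak{h}}
\def\sk{\mathfrak{s}}
\def\XX{\mathbb{X}}
\def\YY{\mathbb{Y}}
\def\KK{\mathscr{K}}
\def\NN{\mathscr{N}}
\def\sm{\sqrt{\mu}}

\begin{document}

\title{Prandtl Layer of Stationary Boltzmann Equation at Finite Mach Number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider the stationary hard-sphere Boltzmann equation in a periodic channel with diffusive walls, which slide at any nonzero subsonic speed. The wall velocity and temperature vary along the walls with an amplitude that is small but independent of the Knudsen number $\e$. We construct a positive solution for every small $\e$ and prove that it is approximated, in weighted $L^{\infty}$, by a compressible Euler flow together with nonlinear compressible Prandtl layers of thickness $\sqrt{\e}$. We also identify the Knudsen layers beneath them, and derive the boundary layer laws for skin friction and heat transfer. The proof rests on a kinetic estimate at the parabolic scale, which holds in the whole subsonic range.
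\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Problem Presentation}

A gas of hard spheres fills the channel $\Omega=\mathbb{T}\times(0,1)\ni(x,y)$, where $\mathbb{T}=\R/2\pi\mathbb{Z}$. Its density $F(x,y,v)$, $v\in\R^3$, satisfies
\begin{equation}\label{BE}
\left\{
\begin{aligned}
\e\, v\cdot\nabla F&=Q[F,F]&&\text{in }\Omega\times\R^3,\\
F&=P_j[F]&&\text{for }y=j\text{ and }(-1)^jv_2>0,\quad j=0,1.
\end{aligned}\right.
\end{equation}
Here $v\cdot\nabla=v_1\p_x+v_2\p_y$, $\e$ is the Knudsen number, and
\[
Q[F,G]=\frac12\int_{\R^3}\int_{\mathbb{S}^2}|(v-v_*)\cdot\omega|\,\big(F'G_*'+F_*'G'-FG_*-F_*G\big)\ud\omega\ud v_*,
\]
with $v'=v-((v-v_*)\cdot\omega)\omega$ and $v_*'=v+v_*-v'$. The wall $y=j$ has velocity $u_j(x)e_1$ and temperature $T_j(x)$, so that
\[
P_j[F]=\frac{1}{2\pi T_j^2}\exp\Big(-\frac{|v-u_je_1|^2}{2T_j}\Big)\int_{(-1)^jv_2<0}F|v_2|\ud v .
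\]
The speed of sound at unit temperature is $\sqrt{5/3}$. We fix $U$ and assume that
\begin{equation}\label{data}
0<U<\sqrt{5/3},\qquad \nm{u_j-U}_{C^{n_0}}+\nm{T_j-1}_{C^{n_0}}\le\eta,
\end{equation}
where $n_0$ is a large absolute integer. The constant $\eta$ is small, but \emph{it does not depend on $\e$}. Hence the Mach number stays fixed as $\e\to0$, and the Reynolds number is of order $\e^{-1}$.

Let $\overline g$ denote the average of $g$ in $x$. The amount of gas is fixed by prescribing the mean pressure on the wall:
\begin{equation}\label{normal}
\int_{\R^3}v_2^2\,\overline{F}(0,v)\ud v=1.
\end{equation}
All functions below are even in $v_3$.

\subsection{Linearization}

We parametrize Maxwellians by $V=(p,u,m,T)$, that is, by pressure, tangential velocity, normal mass flux and temperature:
\[
M[V]=\frac{\rho}{(2\pi T)^{3/2}}\exp\Big(-\frac{|v-(u,m/\rho,0)|^2}{2T}\Big),\qquad\rho=\frac pT .
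\]
Put $V_*=(1,U,0,1)$, $\mu=M[V_*]$, $\xi=v-Ue_1$, and
\[
\Gamma[f,g]=\mu^{-\frac12}Q[\sm f,\sm g],\qquad \LL[f]=-2\Gamma[\sm,f].
\]
We use the weight $w=\br{\xi}^{\vartheta}$, with an integer $\vartheta\ge3$. Let $\br{\cdot,\cdot}$ be the inner product in $L^2(\R^3)$. The viscosity and the heat conductivity are $\e\gamma_1\sqrt T$ and $\e\gamma_2\sqrt T$, where
\[
\gamma_i=\br{A_i,\LL^{-1}A_i}>0,\qquad A_1=\xi_1\xi_2\sm,\qquad A_2=\tfrac12\xi_2(|\xi|^2-5)\sm .
\]

\subsection{Background and Methods}

\subsubsection{Low Mach Number}

Most of the theory of stationary hydrodynamic limits with walls concerns boundary data at distance $O(\e)$ from a gas at rest. The Reynolds number is then bounded, and the limit is the incompressible Navier-Stokes-Fourier system. Esposito, Guo, Kim and Marra \cite{EGKM} justified it in $L^p$. Wu \cite{Wu} obtained convergence in $L^\infty$ for 2D convex domains by analyzing the Knudsen layer. Further results are in \cite{WO,OW,DLSY}. In the ghost effect \cite{EGMW} the temperature variation is independent of $\e$, but the velocity is still $O(\e)$.

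\subsubsection{Finite Mach Number}

When the Mach number is fixed, the formal theory of Darrozes \cite{Darrozes} and of Sone, Bardos, Golse and Sugimoto \cite{SBGS} (see also \cite{Sone}) predicts three regions:
\begin{enumerate}
\item an interior governed by the compressible Euler equations;
\item a viscous layer of thickness $\sqrt\e$, governed by the nonlinear compressible Prandtl equations;
\item a Knudsen layer of thickness $\e$ and amplitude $\sqrt\e$.
\end{enumerate}
This is the regime of classical aerodynamics. To our knowledge, the prediction has not been justified for any stationary flow with a nontrivial Prandtl layer.

The closest stationary results are those of Esposito, Lebowitz and Marra \cite{ELM1,ELM2}. Their flows depend only on $y$, and no Prandtl layer forms. The recent work \cite{CZ} on Couette flow is at fixed Knudsen number. For the evolutionary equation, compressible Euler limits in a half-space were obtained in \cite{GHW,JLT}, with viscous layers whose amplitude vanishes with $\e$. The works \cite{JK,KN} reach the incompressible Euler and Prandtl equations, for short times and analytic data.

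For the Navier-Stokes equations, stationary Prandtl expansions along moving walls were justified by Guo and Nguyen \cite{GN}. The case of closed streamlines, which goes back to Batchelor \cite{Batchelor} and Wood \cite{Wood}, was treated by Fei, Gao, Lin and Tao \cite{FGLT}; see also \cite{DIN}. Subsonic compressible shear layers are studied in \cite{LYZ}.

\subsubsection{Methods}

Linearizing around the expected solution produces a term of size $\eta/\e$, and the fluid gradients are of size $\eta/\sqrt\e$. Both must be treated as perturbations although $\eta$ is fixed. Our argument has three parts.

\begin{itemize}
\item \textbf{Remainder Estimates.} The energy identity controls only $\sqrt\e$ times the gradient of the fluid variables. We show that the conservation laws also control half a tangential derivative, with no loss in $\e$. This is the scaling of the Prandtl equations. Two combinations of the fluid variables are bounded by interpolation. The other two solve a first-order system, which is elliptic exactly when $U<\sqrt{5/3}$.

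\item \textbf{Nonlinearity.} Four moments of the remainder are moved into the parameters of a local Maxwellian. They are chosen to be differentiable in $y$ up to the walls, despite the kinetic singularity there. In the variables $(p,u,m,T)$, every nonlinear normal flux has the factor $m$, which vanishes on the walls and has zero mean. This compensates the large gradients.

\item \textbf{Expansion.} Displacement by the Prandtl layers drives an interior flow of size $\sqrt\e$. Its Reynolds stress is as large as the viscous stress. We show that it is constant across the channel, and this determines the limiting Euler flow.
\end{itemize}

Several ideas are borrowed. The overall scheme, with a Milne problem and an $L^2$-$L^\infty$ estimate, follows \cite{EGKM,Wu}. Coupling an energy estimate with a tangential estimate, using Hardy's inequality in the layer and treating the mean separately, has its fluid counterpart in \cite{GN,FGLT}. The decomposition around a local Maxwellian is a variant of \cite{LYY}. Wiener norms were used for the Boltzmann equation in \cite{DLSS}. The constancy of the Reynolds stress is a form of the Eliassen-Palm theorem \cite{EP}.

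\subsection{Main Theorem}

The Prandtl problem at the wall $y=j$ is posed for $(u,n,T)(x,Y)$ in $\mathbb{T}\times(0,\infty)$:
\begin{equation}\label{Pr}
\left\{
\begin{aligned}
&\p_x(u/T)+\p_Yn=0,\\
&(u/T)\p_xu+n\p_Yu=\p_Y(\gamma_1\sqrt T\p_Yu),\\
&\tfrac52\big((u/T)\p_xT+n\p_YT\big)=\p_Y(\gamma_2\sqrt T\p_YT)+\gamma_1\sqrt T(\p_Yu)^2,\\
&(u,n,T)|_{Y=0}=(u_j,0,T_j),\qquad (u,T)|_{Y=\infty}=(u_j^\infty,T_j^\infty).
\end{aligned}\right.
\end{equation}
The constants $u_j^\infty,T_j^\infty$ are among the unknowns. They supply the boundary values for
\begin{equation}\label{Co}
\big(\gamma_1\sqrt{\hat T}\hat u'\big)'=0,\qquad \big(\gamma_2\sqrt{\hat T}\hat T'+\gamma_1\sqrt{\hat T}\hat u\hat u'\big)'=0,\qquad (\hat u,\hat T)(j)=(u_j^\infty,T_j^\infty).
\end{equation}
Every shear flow at constant pressure solves the stationary Euler equations, and \eqref{Co} selects one of them. Let $d=\min\{y,1-y\}$.

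\begin{theorem}\label{main}
Fix $0<U<\sqrt{5/3}$ and $\vartheta\ge3$. There exist $\eta,\e_0,C>0$ such that the following holds for all wall data satisfying \eqref{data}.
\begin{enumerate}
\item The problem \eqref{Pr} has a solution $(u_j^P,n_j^P,T_j^P)$, which converges exponentially as $Y\to\infty$. The problem \eqref{Co} has a solution $(\hat u,\hat T)$.

\item For every $0<\e\le\e_0$, the equation \eqref{BE} has a positive solution $F^\e$ satisfying \eqref{normal} and
\begin{equation}\label{main1}
w\mu^{-\frac12}\big|F^\e-M[1,u^\e,0,T^\e]\big|\le C\big(\e^{\frac12}+\e^{\frac14}d^{\frac12}\big),
\end{equation}
where
\[
(u^\e,T^\e)=(\hat u,\hat T)(y)+\sum_{j=0,1}\big(u_j^P-u_j^\infty,\,T_j^P-T_j^\infty\big)\Big(x,\frac{|y-j|}{\sqrt\e}\Big).
\]

\item The expansion $F_a$ in \eqref{Fa}, which includes the Knudsen layers, satisfies
\begin{equation}\label{main2}
w\mu^{-\frac12}|F^\e-F_a|\le C\e^{\frac14}(\e+d)^{\frac12}.
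\end{equation}
In particular, on the wall $y=j$ and uniformly in $x$,
\begin{equation}\label{main3}
(-1)^j\int_{\R^3}v_2\begin{pmatrix}v_1\\ \frac12|v-u_je_1|^2\end{pmatrix}F^\e\ud v
=-\sqrt{\e T_j}\begin{pmatrix}\gamma_1\p_Yu_j^P\\ \gamma_2\p_YT_j^P\end{pmatrix}(x,0)+O(\e^{\frac34}).
\end{equation}
\end{enumerate}
\end{theorem}

\begin{remark}
If $(u_j,T_j)$ is not constant, the Prandtl layer has a nonzero amplitude independent of $\e$. The Euler flow then does not take the wall values, and in general it does not take their averages either. For example, if $T_j\equiv1$, then (see Remark \ref{wood})
\begin{equation}\label{BW}
(u_j^\infty)^2=\overline{u_j^2}+O(\eta^3),\qquad T_j^\infty=1+\frac{\gamma_1}{2\gamma_2}\overline{(u_j-\overline{u_j})^2}+O(\eta^3).
\end{equation}
The first relation is the Batchelor-Wood formula.
\end{remark}

\begin{remark}
For $d\ls\e$, the error in \eqref{main2} is $O(\e^{3/4})$, which is smaller than the Knudsen layer. The interior rate $\e^{1/4}$ is probably not optimal. We do not treat curved walls, large $\eta$ or supersonic speeds, and uniqueness is obtained only near $F_a$, in the class described in Section 6.
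\end{remark}

We write $a\ls b$ if $a\le Cb$ with $C$ depending only on $U$ and $\vartheta$. Both $\eta$ and $\e$ are assumed small. Section 2 collects preliminary facts, and Section 3 builds the expansion. Section 4 proves the linear estimates. Section 5 solves the two boundary layer problems, and Section 6 completes the proof of Theorem \ref{main}.

\section{Preliminaries}

\subsection{Linearized Boltzmann Operator}

The null space of $\LL$, among functions even in $\xi_3$, is spanned by the components of
\[
\chi=\mu^{-\frac12}M'[V_*]=\Big(1,\ \xi_1,\ \xi_2,\ \tfrac12(|\xi|^2-5)\Big)\sm .
\]
Let $\pk$ be the orthogonal projection onto it, and $f^\perp=f-\pk f$. The spaces $L^2_\nu$ and $L^2_{1/\nu}$ are $L^2$ with the weights $\nu$ and $1/\nu$. The next lemma is classical; see \cite{Glassey,Guo}.

\begin{lemma}\label{classical}
We have $\LL=\nu-K$, where $\nu_0\br{\xi}\le\nu\ls\br{\xi}$. The operator $K$ is compact on $L^2$, and its kernel is bounded by $C|\xi-\xi'|^{-1}e^{-c|\xi-\xi'|^2}$. Moreover $\pk\Gamma=0$, and for $s\geq0$,
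\begin{gather*}
\br{\LL f,f}\gtrsim\nm{f^\perp}_{L^2_\nu}^2,\qquad \nm{\br{\xi}^{s+1}Kf}_{\infty}\ls\nm{\br{\xi}^sf}_\infty,\\
\nm{\Gamma[f,g]}_{L^2_{1/\nu}}\ls\nm{f}_{L^2_\nu}\nm{g}_{L^2_\nu},\qquad \nm{w\nu^{-1}\Gamma[f,g]}_\infty\ls\nm{wf}_\infty\nm{wg}_\infty .
\end{gather*}
The $L^\infty$ bounds also hold for the gain parts of $K$ and $\Gamma$. Finally, $\LL$ is an isomorphism from $\{\pk f=0,\ wf\in L^\infty\}$ onto $\{\pk S=0,\ w\nu^{-1}S\in L^\infty\}$.
\end{lemma}

The map $V\mapsto\mu^{-1/2}M[V]$ is holomorphic near $V_*$, with values in any polynomially weighted $L^\infty$ space. Therefore
\[
\LL_V[f]=-2\Gamma[\mu^{-\frac12}M[V],f]
\]
is a holomorphic perturbation of $\LL$, and is an isomorphism between the same two spaces.

We measure the fluid part of $f$ by the moments
\begin{equation}\label{ell}
\ell[f]=\br{\xi_2\varphi,f}\in\mathbb{C}^4,\qquad \varphi=\Big(\xi_2,\ \xi_1\xi_2,\ 1,\ \tfrac15\xi_2(|\xi|^2-5)\Big)\sm .
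\end{equation}
Their components are labelled $p,u,m,T$. Gaussian integration gives $\ell[\chi\cdot W]=W$, and so
\begin{equation}\label{ell2}
\nm{f-\chi\cdot\ell[f]}_{L^2_\nu}\ls\nm{f^\perp}_{L^2_\nu}.
\end{equation}
Because of the factor $\xi_2$, the kinetic equation gives $\p_y\ell[f]$ directly.

\subsection{Formulation and Estimates}

From now on we put
\[
h=\sqrt\e,\qquad \ee(y)=e^{-ad/h},
\]
where $a>0$ is a small constant that may be decreased finitely many times. For $g=\sum_kg_ke^{ikx}$ and a Banach space $E$ of functions of $y$ or of $(y,v)$, let
\[
\nm{g}_{A^sE}=\sum_k(1+|k|)^s\nm{g_k}_E .
\]
Then $\nm{g_1g_2}_{A^sL^q}\le\nm{g_1}_{A^sL^\infty}\nm{g_2}_{A^sL^q}$ for $s\ge0$. By power series, a function holomorphic near $V_*$ is bounded in $A^1L^\infty$ when it is evaluated on a field close to $V_*$ in that norm.

For a positive function $\omega(y)$, the notation $g=O(\omega)$ means $|\p_x^ig|\ls\omega$ for $i\le3$. It implies $\nm{g/\omega}_{A^1L^\infty}\ls1$. If $f$ also depends on $v$, then $f=O(\omega)$ means $w|\p_x^if|\ls\omega$, and $f=O_\nu(\omega)$ means $f/\nu=O(\omega)$. For a density $G$, these symbols refer to $G/\sm$.

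\begin{lemma}\label{interp}
If $\Theta\in H^1(0,1)$ and $\Theta=\p_yB_1+B_2$, then for $0<l\le1$,
\[
\nm{\Theta}_2\ls l^{-1}\nm{B_1}_2+\nm{B_2}_2+l\nm{\p_y\Theta}_2 .
\]
\end{lemma}
\begin{proof}
Divide $(0,1)$ into intervals of length comparable to $l$. On each one, take the average of $\Theta$ against a bump function. Integration by parts bounds this average in terms of $B_1$ and $B_2$, and Poincar\'e's inequality bounds its difference from $\Theta$. Now sum the squares.
\end{proof}

Let $\pp^w[f]=\mu^{-1/2}P_j[\sm f]$ on the wall $y=j$, and let $\pp$ be the same operator for $(u_j,T_j)=(U,1)$. Thus $\pp f$ is a multiple of $\sm$. It is the orthogonal projection of the outgoing trace in $L^2(|\xi_2|\ud\xi)$. Incoming data $b$ are said to have \emph{zero flux} if $\int b\sm|\xi_2|\ud\xi=0$ at each wall point, the integral being over incoming velocities.

\section{Asymptotic Analysis}

We use here Theorems \ref{Prandtl} and \ref{Milne}, which are proved independently in Section 5. The first provides solutions of \eqref{Pr}. Their normal fluxes $n_j^P$ have zero mean and converge to functions $n_j^\infty(x)=O(\eta)$.

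\subsection{Interior Expansion}

The fluxes of $(1,v_1,v_2,|v|^2/2)$ carried by $M[V]$ in the directions $x$ and $y$ are
\begin{equation}\label{flux}
\mathcal{X}(V)=\rho u\,\hh(V)+(0,p,0,0),\qquad \mathcal{Y}(V)=m\,\hh(V)+(0,0,p,0),
\end{equation}
where $\hh=(1,u,m/\rho,H)$ and $H=\frac12(u^2+m^2/\rho^2)+\frac52T$.

For a field $V(x,y)$ near $V_*$, put $M^\circ=M[1,u,0,T]$. The function $v_2\p_yM^\circ$ has zero mass, momentum and energy. So there is a unique $G[V]$ with these moments equal to zero and
\begin{equation}\label{CE}
2Q[M^\circ,G[V]]=\e v_2\p_yM^\circ .
\end{equation}
It is odd in $v_2$, linear in $\e\p_y(u,T)$, and holomorphic in $(u,T)$. By Galilean invariance and the homogeneity of $Q$, the fluxes of $M[V]+G[V]$ are
\begin{gather*}
\mathbf{X}[V]=\mathcal{X}(V)-\e\big(0,0,\gamma_1\sqrt T\p_yu,0\big),\qquad \mathbf{Y}[V]=\mathcal{Y}(V)-\e\mathcal{D}[V],\\
\mathcal{D}[V]=\sqrt T\big(0,\ \gamma_1\p_yu,\ 0,\ \gamma_2\p_yT+\gamma_1u\p_yu\big).
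\end{gather*}

The linearization of \eqref{Co} at $(U,1)$ is an invertible Dirichlet problem. The implicit function theorem therefore gives a smooth solution $\hat V=(1,\hat u,0,\hat T)=V_*+O(\eta)$, and $\mathcal{D}[\hat V]$ is constant. Put
\[
\alpha=\hat u/\hat T>0,\qquad \lambda=\hat T/\hat u^2-\tfrac35>0,
\]
where the last inequality is the subsonic condition. Let $\Xi$ be the solution with zero mean in $x$ of the elliptic problem
\[
\p_y(\lambda^{-1}\p_y\Xi)+\alpha\hat u\,\p_x^2\Xi=0,\qquad \alpha\,\p_x\Xi=(-1)^jn_j^\infty\ \text{ on }y=j .
\]
Define $\tilde V=(\tilde p,\tilde u,\tilde m,\tilde T)$ by
\[
\tilde p=\lambda^{-1}\p_y\Xi,\qquad\tilde u=-\hat u'\Xi-\tilde p/\alpha,\qquad\tilde m=\alpha\p_x\Xi,\qquad\tilde T=-\hat T'\Xi+\tfrac25\hat T\tilde p .
\]
This field has zero mean, and it is $O(\eta)$ together with its derivatives. Finally, put $q(y)=\text{const}-\hat T\,\overline{\tilde m^2}$ with $q(0)=0$, and
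\[
V^o=\hat V+h\tilde V+h^2(q,0,0,0).
\]

\begin{lemma}\label{outer}
We have $\p_x\mathbf{X}[V^o]+\p_y\mathbf{Y}[V^o]=O(h^2)$ and $\overline{\mathbf{Y}[V^o]}=\mathrm{const}+O(h^3)$.
\end{lemma}
\begin{proof}
Let $\hat H=\frac12\hat u^2+\frac52\hat T$ and $\tilde H=\hat u\tilde u+\frac52\tilde T$. Then $\tilde H=-\hat H'\Xi$, and $\alpha(\tilde p+\tilde u/\hat u-\tilde T/\hat T)=-\p_y(\alpha\Xi)$. It follows that
\begin{align*}
\alpha\p_x(\tilde p+\tilde u/\hat u-\tilde T/\hat T)+\p_y\tilde m&=0,&\alpha\p_x\tilde u+\hat u'\tilde m+\p_x\tilde p&=0,\\
\hat u\p_x\tilde m+\p_y\tilde p&=0,&\alpha\p_x\tilde H+\hat H'\tilde m&=0 .
\end{align*}
These are the Euler equations linearized at $\hat V$, which proves the first claim. Next,
\[
\overline{\mathbf{Y}[V^o]}=(0,0,1,0)+h^2\Big(\big(0,\ \overline{\tilde m\tilde u},\ \hat T\,\overline{\tilde m^2}+q,\ \overline{\tilde m\tilde H}\big)-\mathcal{D}[\hat V]\Big)+O(h^3).
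\]
Since $\overline{\Xi\,\p_x\Xi}=0$, we have $\overline{\tilde m\tilde H}=0$ and $\overline{\tilde m\tilde u}=-\overline{\tilde p\,\p_x\Xi}$. The latter is constant, because
\[
\p_y\overline{\tilde p\,\p_x\Xi}=-\alpha\hat u\,\overline{\p_x^2\Xi\,\p_x\Xi}+\lambda\,\overline{\tilde p\,\p_x\tilde p}=0 .\qedhere
\]
\end{proof}

\subsection{Boundary Layer Expansion}

Near the wall $y=j$ we use $Y=|y-j|/h$ and $\zeta=|y-j|/\e$. The Prandtl layer is
\[
V_j^B=\Big(0,\ u_j^P-u_j^\infty,\ (-1)^jh\,(n_j^P-n_j^\infty),\ T_j^P-T_j^\infty\Big)(x,Y).
\]
Let $V_j^P=(1,u_j^P,0,T_j^P)$ and $V_j^w=(1,u_j,0,T_j)$. On the wall, $G[V_j^P]=hG_j(x,v)$, where $G_j=O(\eta)$ is independent of $\e$.

The term $hG_j$ violates the boundary condition. We correct it by solving the Milne problem
\begin{equation}\label{Kn}
\left\{
\begin{aligned}
&(-1)^jv_2\p_\zeta\KK_j=2Q[M[V_j^w],\KK_j],\qquad \KK_j|_{\zeta=\infty}=0,\\
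&\KK_j|_{\zeta=0}+M'[V_j^w]c_j+G_j=0\quad\text{for }(-1)^jv_2>0,
\end{aligned}\right.
\end{equation}
for the unknowns $\KK_j(x,\zeta,v)$ and $c_j(x)=(c_{j,p},c_{j,u},0,c_{j,T})$. By Theorem \ref{Milne}, $\KK_j=O(\eta e^{-a\zeta})$ and $c_j=O(\eta)$, and the same bounds hold for $\p_x\KK_j$ and $\p_xc_j$. The normal fluxes of mass, momentum and energy of $\KK_j$ do not depend on $\zeta$, so they vanish.

\subsection{Matching Procedure}

Let $\sigma_j(y)$ be a smooth cutoff, equal to $1$ for $|y-j|\le\frac14$ and to $0$ for $|y-j|\ge\frac12$. Put $V_j^s=(0,\ c_{j,u}-\tilde u|_{y=j},\ 0,\ c_{j,T}-\tilde T|_{y=j})$, and define
\begin{equation}\label{Fa}
\begin{gathered}
V_a=V^o+\sum_j\sigma_j\big(V_j^B+he^{-Y}V_j^s\big),\qquad G_a=G[V_a]+h\sum_j\sigma_j\KK_j,\\
F_a=M[V_a]+G_a .
\end{gathered}
\end{equation}
Write $V_a=(p_a,u_a,m_a,T_a)$. By construction,
\begin{equation}\label{Va}
\begin{gathered}
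V_a-V_*=O(\eta),\qquad m_a,\ p_a-1=O(\eta h),\qquad \p_yV_a=O\big(\eta(1+\ee/h)\big),\\
\p_xV_a,\ \p_ym_a,\ \p_yp_a=O\big(\eta(\ee+h)\big),\qquad G_a=O\big(\eta h(\ee+h)\big).
\end{gathered}
\end{equation}
Also $\overline{m_a}=0$, $m_a=0$ on the walls, $\overline{p_a}(0)=1$, and $\int v_2G_a\ud v=\int v_2^2G_a\ud v=0$. The errors are
\[
S_a=\mu^{-\frac12}\big(\e^{-1}Q[F_a,F_a]-v\cdot\nabla F_a\big),\qquad b_a=(\pp^w-1)[\mu^{-\frac12}F_a].
\]

\begin{lemma}\label{residual}
We have $S_a=O_\nu(\ee+h)$ and $\pk S_a=O(h\ee+h^2)$. Moreover $\pk\overline{S_a}=\p_y\Phi_a$, where $\Phi_a=O(h^2\ee+h^3)$ and $\br{\sm,\Phi_a}=0$. Finally, $b_a=O(h^2)$ has zero flux.
\end{lemma}
\begin{proof}
The errors due to the cutoffs are $O(h^3\ee)$ after decreasing $a$. We omit them, and by symmetry we work in $y\le\frac12$.

\step{1: Size of $S_a$.}
Let $M_a=M[V_a]$ and $M^\circ=M[1,u_a,0,T_a]$. By \eqref{CE} and \eqref{Kn},
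\begin{align*}
\sm S_a={}&-(v\cdot\nabla M_a-v_2\p_yM^\circ)-v\cdot\nabla G[V_a]+\e^{-1}\big(2Q[M_a-M^\circ,G[V_a]]+Q[G_a,G_a]\big)\\
&+2h^{-1}Q[M_a-M[V_0^w],\KK_0]-hv_1\p_x\KK_0 .
\end{align*}
The first line is $O_\nu(\ee+h)$, by \eqref{Va} and $\e\p_y^2V_a=O(\ee+h^2)$. Since $V_a-V_0^w=O(h+y/h)=O(h(1+\zeta))$, the second line is $O_\nu(\ee)$.

\step{2: Conservation laws.}
The Knudsen layer has no normal flux, and its tangential flux is $O(h\ee)$. So it suffices to consider $\mathbf{X}[V_a]$ and $\mathbf{Y}[V_a]$.

The difference $V_a-V^o$ decays exponentially in $Y$ and has no pressure component. With $y=hY$ we have $V^o=\hat V(0)+O(h(1+Y))$, and the mass flux component of $V^o$ is $hn_0^\infty+O(h^2Y)$. Taylor expansion gives
\begin{align*}
\mathbf{X}[V_a]-\mathbf{X}[V^o]&=\mathcal{X}(V_0^P)-\mathcal{X}(\hat V(0))+O(h\ee),\\
\mathbf{Y}[V_a]-\mathbf{Y}[V^o]&=h\mathcal{B}+O(h^2\ee),\qquad\mathcal{B}=n_0^P\hh(V_0^P)-n_0^\infty\hh(\hat V(0))-h\mathcal{D}[V_0^P].
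\end{align*}
The same remainder bounds hold after applying $\p_x$ or $\p_Y$.

The function $\mathcal{B}(x,Y)$ is independent of $h$ and decays in $Y$. The equations \eqref{Pr} say exactly that $\p_x\mathcal{X}(V_0^P)+\p_Y\mathcal{B}=0$. Averaging in $x$ shows that $\overline{\mathcal{B}}=0$. Together with Lemma \ref{outer}, this proves the claims on $\pk S_a$ and $\Phi_a$. The mass component of $\Phi_a$ vanishes because $\overline{m_a}=0$.

\step{3: Boundary condition.}
On the wall, $V_a=V_0^w+h(\tilde p,c_{0,u},0,c_{0,T})+O(h^2)$ and $G[V_a]=hG_0+O(h^2)$. By \eqref{Kn}, for incoming velocities,
\[
F_a=\big(1+h(\tilde p-c_{0,p})\big)M[V_0^w]+O(h^2).
\]
The incoming and outgoing mass fluxes of $F_a$ are equal. Hence $b_a=O(h^2)$, and $b_a$ has zero flux.
\end{proof}

\section{Remainder Estimates}

This section treats the linear problem
\begin{equation}\label{lin}
v\cdot\nabla R+\e^{-1}\LL[R]=S,\qquad R=\pp[R]+b\ \text{ for incoming velocities}.
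\end{equation}
The data are triples $(S,b,\Phi)$ such that $b$ has zero flux, $\Phi(y)$ takes values in the null space of $\LL$, and
\[
\pk\overline{S}=\p_y\Phi,\qquad\br{\sm,\Phi}=0 .
\]
Let $\YY$ be the Banach space of such triples with the norm $\sum_k(1+|k|)\sk_k$, where
\[
\sk_k=h\nm{S_k}_{L^2_{1/\nu}}+\e\nm{w\nu^{-1}S_k}_\infty+\nm{wb_k}_\infty+
\begin{cases}|k|^{-\frac12}\nm{\pk S_k}_2,&k\ne0,\\ h^{-1}\nm{\Phi}_2,&k=0.\end{cases}
\]
Norms are now taken in $(y,v)$, or in $y$ alone. Lemma \ref{residual} and $\nm{\ee}_2\ls h^{1/2}$ give
\begin{equation}\label{res}
\nm{(S_a,b_a,\Phi_a)}_\YY\ls h^{\frac32}.
\end{equation}

Each Fourier mode $f=R_k$ solves
\begin{equation}\label{mode}
ikv_1f+\xi_2\p_yf+\e^{-1}\LL[f]=S_k,\qquad f=\pp[f]+b_k .
\end{equation}
We put $Z=\ell[f]$. When $k=0$, we impose the normalization $Z_p(0)=0$.

\subsection{$L^2$ Estimates}

\begin{lemma}\label{L2}
The problem \eqref{mode} has a unique solution $f\in L^2_\nu$. With $\kappa=\min\{|k|,\e^{-1}\}$,
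\begin{equation}\label{L2a}
h^{-1}\nm{f-\chi\cdot Z}_{L^2_\nu}+\kappa^{\frac12}\nm{Z}_2\ls\sk_k .
\end{equation}
Moreover $Z_m(0)=Z_m(1)=0$, and $Z_m\equiv0$ if $k=0$. If $|k|\le\e^{-1}$, then
\begin{equation}\label{L2b}
h\nm{\p_yZ}_2+(1+|k|)^{-\frac12}\nm{\p_yZ_m}_2+|Z(0)|+|Z(1)|\ls\sk_k .
\end{equation}
\end{lemma}
\begin{proof}
We drop the index $k$ on $S$, $b$ and $\sk$, and first prove the a priori estimates.

\step{1: Energy estimate.}
Let $|\cdot|_+$ be the norm of the outgoing traces in $L^2(|\xi_2|\ud\xi)$, and put
\[
D=h^{-1}\nm{f^\perp}_{L^2_\nu}+|(1-\pp)f|_+ .
\]
Multiply \eqref{mode} by the conjugate of $f$, integrate, and take the real part. Since $b$ has zero flux, it is orthogonal to $\pp f$. We obtain
\begin{equation}\label{energy}
D^2\ls\sk^2+\Big|\int_0^1\br{S,f}\ud y\Big| .
\end{equation}
By \eqref{ell2}, $\nm{f-\chi\cdot Z}_{L^2_\nu}\ls hD$. Since $\ell[\sm]=(1,0,0,0)$, on both walls we have
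\begin{equation}\label{bdry}
Z_m=0,\qquad |Z_u|+|Z_T|\ls D+\sk .
\end{equation}
Testing \eqref{mode} with $\varphi$ gives
\begin{equation}\label{dZ}
\p_yZ=\br{S-\e^{-1}\LL f-ikv_1f,\varphi}.
\end{equation}
The components $\varphi_p$ and $\varphi_m$ are in the null space of $\LL$. Hence
\begin{equation}\label{dZ2}
h\nm{\p_yZ}_2\ls\sk+D+h|k|\nm{f}_2,\qquad \nm{\p_yZ_p}_2+\nm{\p_yZ_m}_2\ls\nm{\pk S}_2+|k|\nm{f}_2 .
\end{equation}

\step{2: Conservation laws for $k\neq0$.}
Put $N=\kappa^{1/2}\nm{Z}_2$, and note that $\nm{\pk S}_2\ls\kappa^{1/2}\sk$ and $h\kappa^{1/2}\le1$. Define
\[
\Theta_1=Z_p+UZ_u,\qquad\Theta_2=\tfrac52Z_T-Z_p .
\]
Testing \eqref{mode} with the four components of $\chi$ gives
\begin{align}
ik\big(Z_u+U(Z_p-Z_T)\big)+\p_yZ_m&=ikE+\varsigma,\label{c1}\\
ik\,\Theta_1&=ikE+\p_yE+\varsigma,\label{c2}\\
ikUZ_m+\p_yZ_p&=ikE+\varsigma,\label{c3}\\
ikU\,\Theta_2&=ikE+\p_yE+\varsigma.\label{c4}
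\end{align}
Each occurrence of $E$ stands for a moment of $f-\chi\cdot Z$, so $\nm{E}_2\ls hD$. Each occurrence of $\varsigma$ stands for a moment of $\pk S$.

Apply Lemma \ref{interp} to \eqref{c2} and \eqref{c4}, with $l=\tau h\kappa^{1/2}/|k|$ and $0<\tau<1$. Using \eqref{dZ2} and $\nm{f}_2\ls\nm{Z}_2+hD$, we find
\begin{equation}\label{Theta}
\begin{aligned}
\kappa^{\frac12}\nm{\Theta_i}_2&\ls\kappa^{\frac12}\Big(\frac{hD}{l|k|}+hD+\frac{\kappa^{\frac12}\sk}{|k|}+\frac lh(\sk+D)+l|k|\big(\nm{Z}_2+hD\big)\Big)\\
&\ls\tau^{-1}D+\sk+\tau N .
\end{aligned}
\end{equation}

\step{3: Subsonic estimate.}
Eliminate $Z_u=(\Theta_1-Z_p)/U$ and $Z_T=\frac25(\Theta_2+Z_p)$. Then \eqref{c1} and \eqref{c3} become
\[
\p_yZ_m=ik\beta Z_p+r_1,\qquad\p_yZ_p=-ikUZ_m+r_2,\qquad \beta=\frac1U-\frac{3U}5>0 .
\]
By \eqref{Theta}, $\kappa^{1/2}|k|^{-1}\nm{r_i}_2\ls\tau^{-1}D+\sk+\tau N$. Let a star denote complex conjugation. Since $Z_m$ vanishes on the walls,
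\[
0=\int_0^1\p_y(Z_mZ_p^*)\ud y=ik\big(\beta\nm{Z_p}_2^2+U\nm{Z_m}_2^2\big)+\int_0^1(r_1Z_p^*+Z_mr_2^*)\ud y .
\]
Thus $\nm{Z_p}_2+\nm{Z_m}_2\ls|k|^{-1}(\nm{r_1}_2+\nm{r_2}_2)$. With \eqref{Theta}, this yields $N\ls\tau^{-1}D+\sk+\tau N$. Fixing $\tau$ small, we get $N\ls D+\sk$.

Now $\br{S,f}=\br{\pk S,\pk f}+\br{S,f^\perp}$, so the integral in \eqref{energy} is at most $C\sk(N+D)$. Therefore $D+N\ls\sk$, which is \eqref{L2a}.

If $|k|\le\e^{-1}$, then $\nm{f}_2\ls|k|^{-1/2}\sk$. So \eqref{dZ2} gives the derivative bounds in \eqref{L2b}, and also $\nm{\p_yZ_p}_2\ls|k|^{1/2}\sk$. Hence
\[
\nm{Z_p}_\infty^2\ls\nm{Z_p}_2^2+\nm{Z_p}_2\nm{\p_yZ_p}_2\ls\sk^2 .
\]
The other boundary values are bounded by \eqref{bdry}.

\step{4: The mean.}
Let $k=0$. Since $\p_y\Phi=\pk S$, we have $\nm{\Phi}_\infty^2\ls\nm{\Phi}_2^2+\nm{\Phi}_2\nm{\p_y\Phi}_2\ls\sk^2$. By \eqref{dZ} and the normalization,
\[
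Z_m\equiv0,\qquad Z_p(y)=\br{\Phi(y)-\Phi(0),\xi_2\sm}.
\]
With \eqref{bdry} and \eqref{dZ2}, it follows that $|Z(0)|+|Z(1)|+h\nm{\p_yZ}_2\ls D+\sk$. Write
\[
\br{S,f}=\br{S,f-\chi\cdot Z}+\br{\p_y\Phi,\chi\cdot Z},
\]
and integrate the last term by parts in $y$. The integral in \eqref{energy} is then at most $C\sk(D+\sk)$. So $D\ls\sk$, and both estimates follow.

\step{5: Existence.}
Let $\mathcal{T}$ be the inverse of $ikv_1+\xi_2\p_y+\nu/\e$ with zero incoming data. Approximate $K$ in norm by finite rank operators whose kernels are supported in compact subsets of $\{\xi_2\neq0\}$. For these, the explicit formula for $\mathcal{T}$ shows that the composition is Hilbert-Schmidt. Hence $\mathcal{T}K$ is compact on $L^2$. Since $\pp$ has rank two, \eqref{mode} is a Fredholm problem of index zero.

For $k\ne0$ its kernel is trivial, by the estimates above. For $k=0$ without the normalization, the kernel is spanned by $\sm$. So there is a single solvability condition. It must be the balance of mass, which our data satisfy.
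\end{proof}

\subsection{$L^\infty$ Estimates}

From here on, $L^\infty$ norms include the traces on the walls.

\begin{lemma}\label{Linf}
Let $f\in L^2_\nu$ solve \eqref{mode}, with data that need not satisfy any flux condition. Then, uniformly in $k$,
\[
\nm{wf}_\infty\ls B:=h^{-1}\nm{f}_2+\e\nm{w\nu^{-1}S_k}_\infty+\nm{wb_k}_\infty .
\]
\end{lemma}
\begin{proof}
Write $\pp f=a_j\sm$ on $y=j$, and let $A=|a_0|+|a_1|$. For $\xi_2>0$, Duhamel's formula gives
\begin{equation}\label{Duh}
|f(y,\xi)|\le e^{-\frac{\nu y}{\e\xi_2}}|f(0,\xi)|+\int_0^y\frac{1}{\e\xi_2}e^{-\frac{\nu(y-y')}{\e\xi_2}}|Kf+\e S_k|(y',\xi)\ud y',
\end{equation}
and there is a symmetric formula for $\xi_2<0$. The kernel of $K$ is square integrable, uniformly in $\xi$. Hence $\nm{Kf(\cdot,\xi)}_{L^2_y}\ls\nm{f}_2$, and the Cauchy-Schwarz inequality yields
\[
|f(y,\xi)|\ls e^{-\frac{\nu y}{\e\xi_2}}A\sm+B\big(1+|\xi_2|^{-\frac12}\big).
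\]
Integrate this on the outgoing boundary against $|\xi_2|\sm$. Since $\nu\ge\nu_0|\xi_2|$, we get $A\ls e^{-\nu_0/\e}A+B$, and so $A\ls B$.

The kernel bound in Lemma \ref{classical} shows that $K$ maps functions dominated by $1+|\xi_2|^{-1/2}$ to bounded functions. Thus $\nm{Kf}_\infty\ls B$, and \eqref{Duh} gives $\nm{f}_\infty\ls B$. Each further use of \eqref{Duh} and Lemma \ref{classical} gains a power of $\br{\xi}$. After $\vartheta$ such steps we reach the claim.
\end{proof}

We split the solution of \eqref{lin} as
\begin{equation}\label{split}
R=\chi\cdot W+R^\sharp,\qquad W=\sum_{|k|\le1/\e}\ell[R_k]e^{ikx}.
\end{equation}
Let $\XX$ be the space of pairs $(W,R^\sharp)$ such that $W$ has only frequencies $|k|\le\e^{-1}$, $W_m=0$ on the walls, and $\overline{W_m}=0$. We regard the wall values as part of $R^\sharp$, and denote the pair by $R$. The norm is $\nm{R}_\XX=\sum_k(1+|k|)\mathfrak{n}_k$, where
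\begin{align*}
\mathfrak{n}_k={}&|k|^{\frac12}\nm{W_k}_2+h\nm{\p_yW_k}_2+(1+|k|)^{-\frac12}\nm{\p_y(W_m)_k}_2+|W_k(0)|+|W_k(1)|\\
&+\e\nm{\p_yW_k}_\infty+h^{-1}\nm{R_k^\sharp}_{L^2_\nu}+\nm{wR_k^\sharp}_\infty .
\end{align*}
For $1\le|k|\le\e^{-1}$, the one-dimensional Sobolev inequality gives
\begin{equation}\label{sob}
\e|k|\nm{W_k}_\infty\ls(\e|k|)^{\frac34}\big(|k|^{\frac12}\nm{W_k}_2+h\nm{\p_yW_k}_2\big).
\end{equation}

\begin{theorem}\label{linear}
The problem \eqref{lin} has a unique normalized solution, and it satisfies $\nm{R}_\XX\ls\nm{(S,b,\Phi)}_\YY$, uniformly in $\e$.
\end{theorem}
\begin{proof}
We show that $\mathfrak{n}_k\ls\sk_k$. If $|k|>\e^{-1}$, then \eqref{L2a} gives $h^{-1}\nm{R_k}_{L^2_\nu}\ls\sk_k$, and Lemma \ref{Linf} gives the rest.

Let $|k|\le\e^{-1}$, so that $W_k=Z$. After Lemma \ref{L2}, only the two $L^\infty$ norms remain. Extend $Z$ by constants outside $(0,1)$, and let $Z^\e$ be its mollification at scale $\e$. Then
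\[
h^{-1}\nm{Z-Z^\e}_2+\nm{Z-Z^\e}_\infty+\e\nm{\p_yZ^\e}_\infty\ls h\nm{\p_yZ}_2\ls\sk_k .
\]
The function $R_k-\chi\cdot Z^\e$ solves \eqref{mode} with the data
\[
S_k-(ikv_1+\xi_2\p_y)\chi\cdot Z^\e,\qquad b_k-(1-\pp)[\chi\cdot Z^\e].
\]
By Lemma \ref{Linf}, \eqref{L2a}, \eqref{L2b} and \eqref{sob}, we obtain $\nm{w(R_k-\chi\cdot Z^\e)}_\infty\ls\sk_k$. Hence $\nm{wR_k^\sharp}_\infty\ls\sk_k$. Since $\LL R_k=\LL R_k^\sharp$, the identity \eqref{dZ} and \eqref{sob} now give $\e\nm{\p_yZ}_\infty\ls\sk_k$.
\end{proof}

\section{Well-Posedness of Prandtl and Milne Problems}

\subsection{Prandtl Problem}

Only finitely many derivatives are used in Section 3. We fix an absolute integer $r$ large enough to cover them, and choose $n_0$ accordingly.

\begin{theorem}\label{Prandtl}
Under \eqref{data}, the problem \eqref{Pr} has a solution such that
\[
|u_j^\infty-U|+|T_j^\infty-1|+\nm{n_j^\infty}_{C^r}\ls\eta,\qquad \overline{n_j^P}=0 .
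\]
The functions $u_j^P-u_j^\infty$, $n_j^P-n_j^\infty$, $T_j^P-T_j^\infty$, and their derivatives up to order $r$, are bounded by $C\eta e^{-aY}$.
\end{theorem}
\begin{proof}
\step{1: Von Mises variables.}
Let $\psi$ be the stream function, with $\p_Y\psi=u/T$, $\p_x\psi=-n$ and $\psi|_{Y=0}=0$. In the variables $(x,\psi)$, the system becomes
\begin{equation}\label{VM}
\p_xu=\p_\psi\Big(\frac{\gamma_1u}{\sqrt T}\p_\psi u\Big),\qquad \frac52\p_xT=\p_\psi\Big(\frac{\gamma_2u}{\sqrt T}\p_\psi T\Big)+\frac{\gamma_1u}{\sqrt T}(\p_\psi u)^2 .
\end{equation}
Let $E$ be the space with norm $\sup_\psi e^{a\psi}|g(\psi)|$. We look for each component of $(u-U,T-1)$ in the form $z=c+\phi$, where $c$ is constant, with the norm
\[
|c|+\nm{\phi}_{A^{s+1}E}+\nm{\p_\psi\phi}_{A^{s+\frac12}E}+\nm{\p_\psi^2\phi}_{A^sE}.
\]

\step{2: Linear problem.}
At $(U,1)$, the system \eqref{VM} linearizes to two equations of the form $\p_xz-\varkappa\p_\psi^2z=g$, with $\varkappa>0$. For $k\ne0$, the Dirichlet Green function decays at the rate $\sqrt{|k|/(2\varkappa)}$, which exceeds $2a$ if $a$ is small. It gives
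\[
|k|\nm{\phi_k}_E+|k|^{\frac12}\nm{\phi_k'}_E+\nm{\phi_k''}_E\ls\nm{g_k}_E+|k||z_k(0)| .
\]
For $k=0$, we take $\phi_0(\psi)=-\varkappa^{-1}\int_\psi^\infty\int_{\psi'}^\infty g_0$ and $c=z_0(0)-\phi_0(0)$. Thus $z\mapsto(g,z|_{\psi=0})$ is an isomorphism onto $A^sE\times A^{s+1}$.

\step{3: Nonlinear problem.}
The nonlinear terms are products of an analytic function of $z$ with $z\,\p_\psi^2z$ or $\p_\psi z\,\p_\psi z$. They define an analytic map into $A^sE$ which vanishes to second order. The inverse function theorem gives a unique small solution, of norm $O(\eta)$. Solving \eqref{VM} for $\p_\psi^2z$ and differentiating, we bound higher derivatives in $\psi$ by derivatives in $x$, provided $s$ is large.

To return to $Y$, put
\[
Y=\int_0^\psi\frac Tu\ud\psi'=\frac{T^\infty_j}{u^\infty_j}\psi+\Delta(x)+O(\eta e^{-a\psi}).
\]
This is invertible in $\psi$ because $u>0$. Then $n=-\p_x\psi(x,Y)$ has zero mean and converges exponentially to $n_j^\infty=u_j^\infty\Delta'/T_j^\infty$. The stated bounds follow after decreasing $a$.
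\end{proof}

\begin{remark}\label{wood}
Averaging \eqref{VM} and the resulting equation for $\frac12u^2+\frac52T$, and using the decay, we get
\[
\overline{uT^{-1/2}\p_\psi u}=0,\qquad \overline{uT^{-1/2}\big(\gamma_2\p_\psi T+\gamma_1(u-\overline{u_j})\p_\psi u\big)}=0 .
\]
If $T_j\equiv1$, then $T-1=O(\eta^2)$. So the $\psi$-derivatives of $\overline{u^2}$ and of $\gamma_2\overline T+\frac12\gamma_1\overline{(u-\overline{u_j})^2}$ are $O(\eta^3e^{-a\psi})$. Integration gives \eqref{BW}.
\end{remark}

\subsection{Milne Problem}

\begin{theorem}\label{Milne}
Let $V=(1,u,0,T)$ be close to $V_*$, and let $wg\in L^\infty(\{\xi_2>0\})$. There exist $f$ and $c=(c_p,c_u,0,c_T)$ such that
\[
\xi_2\p_\zeta f+\LL_V[f]=0\ \text{ for }\zeta>0,\qquad f(0)+\mu^{-\frac12}M'[V]c=g\ \text{ for }\xi_2>0,
\]
and $\nm{e^{a\zeta}wf}_\infty+|c|\ls\nm{wg}_\infty$. In these norms, $(f,c)$ is linear in $g$ and holomorphic in $(u,T)$.
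\end{theorem}
\begin{proof}
Consider first the problem
\[
\xi_2\p_\zeta f+\LL f=S,\qquad \pk S=0,\qquad f(0)+\chi\cdot c=g\ \text{ for }\xi_2>0 .
\]
We use the following classical result \cite{BCN,CGS,GP}. If $g\in L^2(\xi_2\ud\xi)$ and $e^{a\zeta}S\in L^2_{1/\nu}$, then this problem has a solution with $c_m=0$ and $f\in L^2_\nu(\R_+\times\R^3)$. We claim that
\begin{equation}\label{Mi}
|c|+\nm{e^{a\zeta}f}_{L^2_\nu}+\nm{e^{a\zeta}wf}_\infty\ls\nm{wg}_\infty+\nm{e^{a\zeta}S}_{L^2_{1/\nu}}+\nm{e^{a\zeta}w\nu^{-1}S}_\infty .
\end{equation}

The fluxes $\br{\xi_2\chi,f}$ are constant in $\zeta$ and square integrable, so they vanish. Therefore
\[
\br{\xi_2f,f}=\br{\xi_2f^\perp,f^\perp}=\br{\xi_2(f+\chi\cdot c),f+\chi\cdot c}.
\]
At $\zeta=0$, this quantity is at most $\int_{\xi_2>0}\xi_2|g|^2\ud\xi$. The energy estimate with the weight $\min\{e^{2a\zeta},n\}$, followed by $n\to\infty$, then bounds $\nm{e^{a\zeta}f^\perp}_{L^2_\nu}$ if $a$ is small.

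Next, $\ell[f](\zeta)=\int_\zeta^\infty\br{\LL f-S,\varphi}\ud\zeta'$. By Young's inequality and \eqref{ell2}, this bounds $\nm{e^{a\zeta}f}_{L^2_\nu}$. The equation then bounds the trace $f(0)$ in $L^2(|\xi_2|\ud\xi)$, and the boundary condition bounds $c$. Finally, the argument of Lemma \ref{Linf}, with $\e=1$ and $a\le\nu_0/2$, bounds $\nm{e^{a\zeta}wf}_\infty$. This proves \eqref{Mi}, and also uniqueness.

For general $V$, replace $S$ by $(\LL-\LL_V)f$, and replace $g$ by $g-(\mu^{-1/2}M'[V]-\chi)c$. By Lemma \ref{classical}, these are perturbations of size $O(|V-V_*|)$ in the norms of \eqref{Mi}. They are holomorphic in $V$, and $\pk(\LL-\LL_V)=0$. A Neumann series completes the proof.
\end{proof}

\section{Hydrodynamic Limits}

For $R=(W,R^\sharp)\in\XX$, put $V=V_a+W$ and
\begin{equation}\label{ansatz}
F=M[V]+G_a+\sm R^\sharp=F_a+\sm(R+\NN),\qquad \NN=\mu^{-\frac12}\big(M[V]-M[V_a]\big)-\chi\cdot W .
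\end{equation}
We use $Q[M[V],M[V]]=0$ and $\LL R=\LL R^\sharp$. Then $F$ solves \eqref{BE} if $R$ solves \eqref{lin} with $S=S_a+S[R]$ and $b=b_a+b[R]$, where
\begin{gather*}
S[R]=-v\cdot\nabla\NN+\e^{-1}\mathcal{Q},\qquad b[R]=(\pp^w-\pp)[R]+(\pp^w-1)[\NN],\\
\sm\,\mathcal{Q}=2Q\big[M[V]-M[V_a],G_a\big]+2Q\big[M[V]-\mu+G_a,\sm R^\sharp\big]+Q\big[\sm R^\sharp,\sm R^\sharp\big].
\end{gather*}
Let $\Phi[R]=-\pk\big[v_2\overline{\NN}\big]$. Since $\pk\mathcal{Q}=0$, we have $\pk\overline{S[R]}=\p_y\Phi[R]$.

\begin{lemma}\label{nonlinear}
The map $R\mapsto(S[R],b[R],\Phi[R])$ is holomorphic from the complex ball $\nm{R}_\XX<\eta h$ into $\YY$. On this ball,
\[
\nm{(S[R],b[R],\Phi[R])}_\YY\ls\eta\nm{R}_\XX .
\]
\end{lemma}
\begin{proof}
Write $\varrho=\nm{R}_\XX$. We use $|W_k(y)|\le|W_k(0)|+|W_k(1)|+\sqrt d\nm{\p_yW_k}_2$, together with $\nm{\sqrt d\,\ee}_2\ls h$ and \eqref{sob}. The definition of the norm then gives
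\begin{align}
h\nm{W}_{A^1L^\infty}+h\nm{\nabla W}_{A^1L^2}+\e\nm{\nabla W}_{A^1L^\infty}+\nm{(\ee+h)W}_{A^1L^2}&\ls\varrho,\label{W1}\\
\nm{\p_xW}_{A^{1/2}L^2}+\nm{\p_yW_m}_{A^{1/2}L^2}+\nm{W_m}_{A^{1/2}L^\infty}+\nm{(1+\ee/h)W_m}_{A^{1/2}L^2}&\ls\varrho.\label{W2}
\end{align}
The bounds on $W_m$ use that it vanishes on the walls.

In particular, $\nm{V_a+tW-V_*}_{A^1L^\infty}\ls\eta$ for $0\le t\le1$. Below, $[1]$ and $[\eta]$ denote coefficients whose norms in $A^1L^\infty$ are at most $C$ and $C\eta$. If they depend on $v$, this holds with any fixed polynomial weight. All such coefficients are convergent power series in $V_a-V_*$ and $W$, so holomorphy follows from the bounds below.

\step{1: Kinetic terms.}
From $\NN=\int_0^1(\mu^{-1/2}M'[V_a+tW]-\chi)W\ud t$, we obtain
\begin{equation}\label{dN}
\NN=[\eta]W,\qquad \p\NN=[\eta]\,\p W+[1]\,W\p V_a\quad\text{for }\p=\p_x,\p_y .
\end{equation}
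By \eqref{Va} and \eqref{W1},
\[
h\nm{v\cdot\nabla\NN}_{A^1L^2}+\e\nm{w\,v\cdot\nabla\NN}_{A^1L^\infty}\ls\eta\varrho .
\]
Next, $G_a=O(\eta h(\ee+h))$ and $\nm{wR^\sharp}_{A^1L^\infty}\le\eta$. So Lemma \ref{classical} gives
\begin{align*}
h^{-1}\nm{\mathcal{Q}}_{A^1L^2_{1/\nu}}&\ls\eta\nm{(\ee+h)W}_{A^1L^2}+\eta h^{-1}\nm{R^\sharp}_{A^1L^2_\nu}\ls\eta\varrho,\\
\nm{w\nu^{-1}\mathcal{Q}}_{A^1L^\infty}&\ls\eta h\nm{W}_{A^1L^\infty}+\eta\nm{wR^\sharp}_{A^1L^\infty}\ls\eta\varrho .
\end{align*}
The wall values of $W$ and $R^\sharp$ are part of the norm, and $\pp^w-\pp$ has size $O(\eta)$. Hence $\nm{wb[R]}_{A^1L^\infty}\ls\eta\varrho$. Since $\int v_2M[V]\ud v=m$ is linear in $V$, the function $\NN$ carries no normal mass flux. Therefore $b[R]$ has zero flux, and $\br{\sm,\Phi[R]}=0$.

\step{2: Fluid terms.}
By \eqref{dN}, \eqref{Va}, \eqref{W1} and \eqref{W2}, we have $\nm{\pk[v_1\p_x\NN]}_{A^{1/2}L^2}\ls\eta\varrho$. By \eqref{flux}, the normal fluxes of $\sm\NN$ are
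\[
J=W_m\big(\hh(V)-\hh(V_*)\big)+m_a\big(\hh(V)-\hh(V_a)\big).
\]
The pressure has cancelled, because it enters $\mathcal{Y}$ linearly. Differentiating,
\[
\p_yJ=[\eta]\,\p_yW_m+[1]\,W_m(\p_yV_a+\p_yW)+[1]\,W\p_ym_a+[1]\,m_a(\p_yW+W\p_yV_a).
\]
The term $W_m\p_yW$ is bounded in $A^{1/2}L^2$ by $C\varrho\cdot h^{-1}\varrho\le C\eta\varrho$. By \eqref{Va}, \eqref{W1} and \eqref{W2}, each of the other terms is also bounded by $C\eta\varrho$. Thus $\nm{\pk S[R]}_{A^{1/2}L^2}\ls\eta\varrho$.

\step{3: The mean flux.}
Write $g_{\neq}=g-\overline g$. Since $W_m$ and $m_a$ have zero mean,
\[
\overline J=\overline{W_m\,\hh(V_a)_{\ne}}+\overline{(W_m+m_a)\big(\hh(V)-\hh(V_a)\big)_{\ne}} .
\]
By \eqref{Va}, $\hh(V_a)_{\ne}=O(\eta(\ee+h))$. Also,
\[
\nm{\big(\hh(V)-\hh(V_a)\big)_{\ne}}_{A^0L^2}\ls\nm{\p_xW}_{A^0L^2}+\nm{W\p_xV_a}_{A^0L^2}\ls\varrho .
\]
Therefore
\[
\nm{\Phi[R]}_2\ls\eta\nm{(\ee+h)W_m}_{A^0L^2}+(\varrho+\eta h)\varrho\ls\eta h\varrho .
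\]
This bounds the last part of the norm in $\YY$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Part (1) was proved in Theorem \ref{Prandtl} and Section 3.1. We turn to (2) and (3).

\step{1: Existence.}
For $R\in\XX$, let $\Lambda[R]$ be the solution given by Theorem \ref{linear} for the data
\[
(S_a,b_a,\Phi_a)+(S[R],b[R],\Phi[R]).
\]
By Lemma \ref{nonlinear} and Cauchy's estimate, $\Lambda$ has Lipschitz constant at most $C\eta$ on the ball $\nm{R}_\XX\le\eta h/2$. Fix $\eta$ so that $C\eta\le\frac12$. By \eqref{res}, $\nm{\Lambda[0]}_\XX\ls h^{3/2}$, which is less than $\eta h/4$ for small $\e$. So $\Lambda$ has a unique fixed point in the ball. It is real, since $\Lambda$ preserves real functions, and
\begin{equation}\label{R}
\nm{R}_\XX\ls h^{\frac32}.
\end{equation}
Define $F^\e$ by \eqref{ansatz}. It solves \eqref{BE} almost everywhere, and $\p_xF^\e$ and $v_2\p_yF^\e$ are bounded.

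On $y=0$ we have $m_a=W_m=0$, $\overline{p_a}=1$ and $\overline{W_p}=0$. Moreover $\ell[\overline{R^\sharp}]=0$ and $\int v_2^2G_a\ud v=0$. Hence \eqref{normal} holds.

\step{2: Error estimates.}
By \eqref{R}, we have $w|R^\sharp|\ls h^{3/2}$ and $|W|\ls h^{3/2}+h^{1/2}\sqrt d$. This proves \eqref{main2}. Since
\[
F_a-M[1,u^\e,0,T^\e]=O(h),
\]
we also obtain \eqref{main1}. On the walls, neither $M[V_a]$ nor $\KK_j$ contributes to the moments in \eqref{main3}, and $G[V_a]=hG_j+O(h^2)$. So \eqref{main3} follows from \eqref{main2} with $d=0$ and the formula for $\mathcal{D}$.

\step{3: Positivity.}
Write $F^\e=\mu+\sm f$, so that $\nm{wf}_\infty\ls\eta$. For small $\eta$, the incoming values $P_j[F^\e]$ are positive, and the collision frequency of $F^\e$ is at least $\nu/2$. Let $F_\pm$ be the positive and negative parts of $F^\e$, and put $g=F_-/\sm$. Then $g\le|f|$, so $wg$ is bounded.

The gain term satisfies $Q^+[F^\e,F^\e]\ge-2Q^+[F_+,F_-]$, and $F_+\le\mu+\sm|f|$. Integrating along backward characteristics and using Lemma \ref{classical}, we find
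\[
wg(x,y,\xi)\le C\big(\nu(\xi)^{-1}+\eta\big)\nm{wg}_\infty .
\]
Choose $\xi_0$ such that $C/\nu\le\frac14$ for $|\xi|\ge\xi_0$. If $\eta$ was fixed small enough, then $C\eta\le\frac14$, and $F^\e>0$ for $|\xi|\le\xi_0$, so that $g$ vanishes there. Thus $\nm{wg}_\infty\le\frac12\nm{wg}_\infty$, and $g=0$. The gain term is therefore nonnegative. Since the incoming values are positive, the same integration gives $F^\e>0$ for $v_2\neq0$.
\end{proof}

\end{document}
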